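\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cZ}{\mathcal Z}
\newcommand{\ee}{\mathbf e}\newcommand{\bc}{\mathbf c}\newcommand{\ii}{\mathrm i}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[The Chen--Yang volume conjecture for fibered links]{The Chen--Yang volume conjecture for fibered links from the quantum torus at root of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

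\begin{abstract}
We prove the Chen--Yang volume conjecture for the mapping torus of every pseudo-Anosov mapping class of a surface with nonempty boundary, that is, for the complement of every hyperbolic fibered link in a closed oriented $3$-manifold. The largest eigenvalue of the mapping class in the $SO(3)$ quantum representations grows at the rate given by the volume, so the Andersen--Masbaum--Ueno conjecture holds at odd levels for these surfaces. The main tool is finite dimensional quantum Teichm\"uller theory. An exact comparison of the cyclic quantum dilogarithm at two neighboring roots of unity shows that twisted traces on the skein algebra concentrate at the hyperbolic holonomy. A Wronskian identity shows that they do not vanish there.
\end{abstract}
\maketitle
\tableofcontents

\section{Background and introduction}

At a root of unity the quantum torus has finite dimensional representations, whose $6j$-symbols are given by the cyclic quantum dilogarithm \cite{FK,K94}. Kashaev built link invariants from them and conjectured that their growth rate is the hyperbolic volume \cite{K97}. The same operators represent flips of triangulated surfaces. Kim \cite{Kim} derived these operators and their relations for polygons from the representation theory of the quantum torus, and Ishibashi \cite{Ish} developed the theory for general marked surfaces. The question behind the subject is whether the operator attached to a mapping class sees the hyperbolic geometry of its mapping torus; see also \cite{BWY}.

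For the Witten--Reshetikhin--Turaev representations this question is part of the volume conjecture of Chen and Yang \cite{CY}. It predicts that the Turaev--Viro invariants of a hyperbolic $3$-manifold $M$ satisfy
\begin{equation}\label{CY}
\lim_{r\to\infty,\ r\text{ odd}}\frac{2\pi}{r}\log TV_r(M;e^{2\pi \ii/r})=\Vol(M).
\end{equation}
It is known for manifolds with special presentations. These include the complements of the figure-eight knot and the Borromean rings \cite{DKY}, fundamental shadow link complements \cite{BDKY} and certain fillings of them \cite{Shen,MWYY}, and one-edge manifolds \cite{MWY}; further references are in \cite{KMW}. Detcherry and Kalfagianni \cite{DK} showed that \eqref{CY} implies the conjecture of Andersen, Masbaum and Ueno \cite{AMU} that pseudo-Anosov classes have infinite order at all large levels. See \cite{Det} for the cases in which the latter is known.

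In the present paper we prove \eqref{CY} for the mapping torus of every pseudo-Anosov mapping class of a surface with nonempty boundary; see Thm.\ref{main}. In particular it holds for all hyperbolic fibered knots and links in $S^3$. No assumption is made on triangulations or on the character variety.

The proof studies the twisted trace $a\mapsto\Tr(a\Lambda)$ on the skein algebra, where $\Lambda$ represents the mapping class. In \S\S2--3 we bound long products of cyclic quantum dilogarithms by the volumes of classical orbits. Instead of deforming a contour, we compare the levels $r$ and $r+8$ at the maximum of a weighted norm. In \S4 we show that an orbit loses volume whenever it leaves the hyperbolic holonomy. In \S5 we deduce that $\Tr(a\Lambda)$ can have the maximal growth rate only if $\Tr\Lambda$ has it. In \S6 we find an insertion $a$ for which this rate is attained.

Several ideas are borrowed. The comparison of levels rests on the factorization of Faddeev's function used by Garoufalidis and Kashaev \cite{GK}, and is in the spirit of the quantum modularity cocycle of \cite{GZ}. Weighted spaces of entire functions are used as in analytic microlocal analysis \cite{Sj}. The realization of Baxter operators by mutations is due to Schrader and Shapiro \cite{SS}. Prop.\ref{rigid} is a quantitative form of the Gromov--Thurston proof of rigidity \cite{Th}. The dual object in \S6 is a state integral of $b$-$6j$ symbols of the kind introduced, and related to volume, by Liu, Ming, Sun, Wu and Yang \cite{LMSWY}.

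{\bf Conventions.} The integer $r$ is odd and large, and
\[
\ee(x)=e^{2\pi\ii x},\qquad A=\ee(1/2r),\qquad q=A^2,\qquad \zeta^x=\ee(2x/r).
\]
Constants $C$ are independent of $r$ and of colors, and may change from line to line. We write $D$ for the Bloch--Wigner function and $v_3$ for its maximum.

The surface $S$ is compact, connected and oriented, with $\partial S\neq\emptyset$. The pseudo-Anosov class $\varphi$ fixes $\partial S$, its mapping torus is $M$, and $V=\Vol(M)$. For a coloring $\bc$ of $\partial S$ by $0,2,\dots,r-3$, the $SO(3)$ theory \cite{BHMV} gives a space $H_\bc$ of dimension at most $r^C$. It carries an action $\pi_\bc$ of the Kauffman bracket skein algebra $\cA$ of $S$, and an operator $\Lambda=\Lambda_\bc$ with $\Lambda\pi_\bc(a)=\pi_\bc(\varphi a)\Lambda$. This operator preserves a nondegenerate Hermitian form for which multicurves are self-adjoint. An odd color $c$ is equivalent to $r-2-c$. Put $\tau_\bc(a)=\Tr(\pi_\bc(a)\Lambda)$. Then $\tau_\bc(ab)=\tau_\bc(b\,\varphi a)$, and up to a normalizing constant \cite{DK}
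\begin{equation}\label{TVtr}
TV_r(M)=\sum_\bc|\tau_\bc(1)|^2 .
\end{equation}

\section{Cyclic quantum dilogarithm and change of level}

In \S\S2--3 we fix the class of $r$ modulo $8$.

\begin{definition}[cyclic quantum dilogarithm; \cite{FK,Kim}]
Let $\ee(w')=1-\ee(2w)$ and $\varkappa=\ee(w'/r)$. Define the $r$-periodic function $\psi_r$ on $w+\Z$ by $\psi_r(w)=1$ and $\psi_r(t+1)=\varkappa\,\psi_r(t)/(1-\zeta^t)$. If $Z^r=\ee(2w)$, let $\Psi(Z)$ act by $\psi_r(t)$ on the $\zeta^t$-eigenspace of $Z$. Thus
\begin{equation}\label{fe}
\Psi(Z)=\varkappa^{-1}(1-Z)\,\Psi(\zeta Z).
\end{equation}
\end{definition}

\begin{definition}
A {\em dilogarithm sum} is a sum with $r$-periodic summand of the form
\[
f_r(\ell)=r^{-n_0}\sum_{t\in(w+\Z^n)/r\Z^n}\ii^{\,b\cdot(t-w)}\,\zeta^{Q(t)+(\ell+\ell_0)\cdot t}\prod_j\psi_r(t_j)^{\varepsilon_j}.
\]
Here $Q$ is a quadratic form with coefficients in $\frac14\Z$, $b\in\Z^n$, $\varepsilon_j\in\{0,\pm1\}$, and the data are independent of $r$. For a $\Z^n$-periodic function $\Theta(\theta)$, we write $f_r(\ell;\Theta)$ for the sum with the factor $\Theta(2t/r)$ inserted.
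\end{definition}

\begin{proposition}[change of level]\label{level}
Let $r'=r+8$, and let $\theta^*\in\C^n$ have $\ee(\theta_j^*)\ne1$ whenever $\varepsilon_j\neq0$. There are entire functions $G_r,G'_r$ on $\C^n$, bounded by $C\exp(C|\im u|^4-|\re u|^4/C)$ and converging locally uniformly to $G,G'$, with the following properties.

{\rm(1)} One has $f_{r'}(\ell;\Theta')=f_r(\ell;\Theta_\ell)$, where
\[
\Theta'(\theta)=\sum_{j\in\Z^n}G'_r\big(\tfrac{r'}r(\theta-j)\big),\qquad
\Theta_\ell(\theta)=\sum_{j\in\Z^n}G_r(\theta-j)\,\ee\big(-\tfrac8{r'}\ell\cdot(\theta-j)\big).
\]

{\rm(2)} $G$ and $G'$ are nonzero at $\theta^*$ and vanish at the other points of $\theta^*+\Z^n$.

{\rm(3)} If $\nu\in\C^n$ and $\varepsilon_j\log|1-\ee(\theta^*_j)|+2\pi\im(\partial_jQ(\theta^*)+2\nu_j)=0$ for all $j$, then
\[
\frac18\log\left|\frac{G(\theta^*)\,\ee(-8\nu\cdot\theta^*)}{G'(\theta^*)}\right|
=\frac1{4\pi}\sum_j\varepsilon_jD(\ee(\theta_j^*))-\sum_j\re\nu_j\,\log|\ee(\theta^*_j)| .
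\]
\end{proposition}

{\it Proof.} We compare the summand of level $r$ at $t$ with that of level $r'$ at $t'=t+4j$. Put $\omega=r'/r$ and $u=2t/r-j$. Then
\[
\frac{2t'}{r'}=\frac u\omega+j=\frac{2t}r-\frac{8u}{r'},\qquad \frac{2Q(t')}{r'}-\frac{2Q(t)}r=4Q(j)-\frac{4Q(u)}\omega .
\]
Since $4Q(j)\in\Z$, the factors other than $\psi$ have ratio $\ee(-8\ell\cdot u/r')$ times a Gaussian in $u$ which tends to $\ee(-4Q(u))$.

Let $\mathsf S$ be Faddeev's function, with $\mathsf S(u+\omega)=(1-\ee(u))\mathsf S(u)$ and $\mathsf S(u+1)=(1-\ee(u/\omega))\mathsf S(u)$. In one variable, the product $\ee(-4w'u/r')\prod_{a=0}^3\mathsf S(u+1+2a/r)$ changes by the same factors as $\psi_{r'}(t')/\psi_r(t)$ under $(t,t')\mapsto(t+1,t'+1)$ and $(t,t')\mapsto(t,t'+4)$. So the two are proportional. The constant is fixed at $t=t'=w$, where $u\to0$ and $\mathsf S(u+1)$ is regular and nonzero. Hence the ratio of the summands is $\Phi_r(u)\ee(-8\ell\cdot u/r')$ for a convergent sequence of meromorphic functions $\Phi_r$.

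The function $\mathsf S$ is a Gaussian times a quotient of two Barnes double gamma functions. So there is a Weierstrass product $E_r$, with zeros tending to the hyperplanes $u_j\in\Z$ ($\varepsilon_j\neq0$), such that $E_r$ and $E_r\Phi_r$ are entire, convergent and $O(e^{C|u|^3})$. Put
\[
G_r'(u)=E_r(u)\prod_j e^{-u_j^4}\,\frac{\sin\pi(u_j-\theta_j^*)}{u_j-\theta_j^*},\qquad G_r=\Phi_rG_r' .
\]
Then (2) holds. Multiply the summand of level $r'$ by $G_r'(u)$ and sum over the pairs $(t,t')$ modulo the simultaneous shifts by $(r,r')$. The two orders of summation give (1).

For $\omega=1$ the logarithmic derivative of $\mathsf S(u+1)$ is $u\,\frac d{du}\log(1-\ee(u))$, so
\[
\log|\mathsf S(u+1)/\mathsf S(1)|=\re u\,\log|1-\ee(u)|+D(\ee(u))/2\pi .
\]
With $\im Q(u)=\re u\cdot\im\nabla Q(u)$ this gives (3). \qed

\section{Chains of flips and Baxter operators}

\subsection{The quantum torus}

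Put one marked point on each boundary circle and fix a triangulation $\Delta$ of $S$. Muller \cite{Mul} embeds the skein algebra of arcs and loops, with the boundary arcs inverted, in the quantum torus generated by the edges of $\Delta$. We keep the elements of degree zero at every marked point, and obtain $\cA\subset\cA^+\subset\T$. In degree zero Muller's commutation exponents in $A$ are even. So $\T$ has a basis of ordered monomials $X^\mu$, $\mu\in L$, with $X^\mu X^{\mu'}=q^{b(\mu,\mu')}X^{\mu+\mu'}$ for an integral bilinear form $b$.

The shear monomial $X_e$ of an interior edge $e$ commutes with $e$ up to $\zeta^{\pm1}$ and commutes with the other edges. Hence the skew part of $b$ is nondegenerate. The squares of the interior edges, divided by boundary arcs, lie in $\cA^+$ and generate a sublattice of finite index. The flip at $e$ is a monomial substitution followed by conjugation with $(Z;\zeta)_\infty$, where $Z=-qX_e$. At $A=1$ a point of the torus is an $SL_2(\C)$-representation of $\pi_1S$ with a point of $\mathbb P^1$ at each marked point, and $Z$ is the shape of the tetrahedron of the flip.

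Fix values $\chi$ for the central elements $X^{r\mu}$. After rescaling the generators, the quotient $\T_\chi$ is the algebra in which $X^{r\mu}=1$. A {\em monomial} of $\T_\chi$ will mean $\ii^a\ee(c/r)X^\mu$ with $a\in\Z$, $c$, $\mu$ independent of $r$. For generic $\chi$, each flip of a given finite sequence is a monomial substitution followed by conjugation with some $\Psi(Z)$. The factors $\varkappa$ are absorbed in the substitution.

\subsection{Generators and Baxter operators}

Call a simple closed curve {\em good} if it is nonzero in $H_1(S;\Z/2)$. The {\em degree} of a multicurve is its intersection number with a fixed ideal triangulation of the interior of $S$.

\begin{lemma}[generators]\label{gens}
There are good curves $\gamma_1,\dots,\gamma_s$ such that every multicurve is a $\Z[A^{\pm1}]$-combination of words in the $\gamma_i$ of no larger degree.
\end{lemma}

{\it Proof.} Normal coordinates of multicurves form a finitely generated monoid, and they add on leading terms of products \cite{AF}. So it suffices to show that indecomposable multicurves are good. Such a multicurve is connected. It does not cross an edge twice in the same direction, since cutting and rejoining there would decompose it. If all its edge weights were $0$ or $2$, we could subtract a simple cycle of the dual graph contained in its support. So it crosses some edge exactly once. \qed

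Put $Q_n(c)=Q_n(\gamma;c)=\prod_{j=0}^{n-1}(1-c\zeta^j\gamma+c^2\zeta^{2j})$. A good curve $\gamma$ is the core of an annulus made of two triangles of some triangulation $\Delta_\gamma$. If $\lambda_0,\lambda_1$ are the crossing edges and $b_1,b_2$ the sides, then with Weyl ordering
\[
\gamma=Y_1+Y_2+Y_3,\qquad Y_1=Y_3^{-1}=\lambda_1/\lambda_0,\qquad Y_2=b_1b_2/\lambda_0\lambda_1 .
\]
We label the edges so that $Y_1Y_2=\zeta Y_2Y_1$. The ratios $Y_i/Y_j$ are products of shear monomials.

\begin{lemma}[factorization; cf.\ \cite{SS}]\label{baxter}
Let $Z_1=\ii Y_1$, $Z_2=\ii Y_2/\varkappa_1$, $Z_3=\ii Y_3/\varkappa_2$, and $P(e)=\Psi(q^eZ_1)\Psi(q^eZ_2)\Psi(q^eZ_3)$ for $e\in\Z$. Then
\[
Q_n(\ii q^e)=(\varkappa_1\varkappa_2\varkappa_3)^n\,P(e)P(e+2n)^{-1}.
\]
\end{lemma}

{\it Proof.} It suffices to treat $n=1$. Apply \eqref{fe} from the middle outwards, using $\Psi(Z_2)Z_3=Z_3\Psi(\zeta Z_2)$ and $\Psi(Z_1)Z_2=Z_2\Psi(\zeta Z_1)$. With $c=\ii q^e$, the right side becomes $(1-cY_3)(1-cY_1)-cY_2=1-c\gamma+c^2$. \qed

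Write $y=\zeta^n$, and write $Q_n(c|x)$ for the value at $\gamma=x+x^{-1}$. Comparing the end factors gives, for $n\ge0$,
\begin{align}
Q_{n+1}(c)&=(1-cy\gamma+c^2y^2)\,Q_n(c),\label{R0}\\
Q_n(c)&=Q_n(\zeta c)+\big(c\gamma-c^2(y+1)\big)(y-1)\,Q_{n-1}(\zeta c),\label{R1}\\
Q_n(c|qx)&=Q_n(qc|x)+\tfrac c{qx}\big(1-\tfrac{cyx}q\big)(y-1)\,Q_{n-1}(qc|x).\label{R2}
\end{align}
On one strand crossing the annulus, right and left multiplication by $\gamma$ are $x+x^{-1}$ and $qx+(qx)^{-1}$, where $Ax$ is a Dehn twist of the strand. So \eqref{R2}, applied to one strand at a time, moves any element of $\cA^+$ from the right of $Q_n$ to its left without leaving $\cA^+$.

\subsection{Chains and their action}

Fix a sequence of flips representing $\varphi$. Orient $M$ so that their tetrahedra represent the fundamental class, and let $\rho_0:\pi_1S\to PSL_2(\C)$ be the restriction of the corresponding holonomy. Let $\cZ\subset\C^s$ be the set of values of $(\gamma_i)$ at $A=1$ on the lifts of $\rho_0$. It is an orbit of a group of sign changes, and no coordinate vanishes on it. Let $g_1,\dots,g_l$ be all the nonconstant monomials of degree at most $2s$ that are constant on $\cZ$. They include the squares, and the $g_a-g_a(\cZ)$ generate the ideal of $\cZ$. Let $g_{l+1},\dots,g_{l+s}$ be the coordinates.

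\begin{definition}
For $e\in\Z^s$ and $n\in\Z_{\ge0}^{l+s}$, the {\em junction} $U(e,n)\in\cA$ is the ordered product $\prod_iQ_{N_i}(\gamma_i;\ii q^{e_i})$, where $N_i=\sum_an_a\deg_ig_a$.
\end{definition}

Fix $k,m\ge1$ and take $m$ junctions with independent variables. In $\T_\chi$ we have
\begin{equation}\label{chain}
U_1\varphi^k\big(U_2\varphi^k(\cdots U_m\varphi^k(a)\cdots)\big)=B\,\iota(a)\,B_0^{-1},
\end{equation}
where $\iota$ is a monomial substitution and $B_0$ is the value of $B$ at $n=0$. Apart from the scalars in Lem.\ref{baxter}, the {\em chain} $B$ is a product $\Psi(Z_1)^{\varepsilon_1}\cdots\Psi(Z_J)^{\varepsilon_J}$ with $\varepsilon_j=\pm1$. Each $Q$ contributes the flips to $\Delta_\gamma$, its own six factors, and the inverse flips. From now on $i$ runs over all the $Q$'s of the chain.

Let $f(\mu,e,n)$ be the coefficient of $X^{-\mu}$ in $B$. Write $\Psi(Z)^\varepsilon=r^{-1}\sum_{t,h}\psi_r(t)^\varepsilon\zeta^{-th}Z^h$, and detect the total exponent by a sum of characters. This exhibits $f$, up to the same scalars, as a dilogarithm sum in which $\ell$ is linear in $(\mu,e,n)$.

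Call the coordinates of $\mu$ and $e$ {\em lattice variables}, and those of $n$ {\em counting variables}. Let $d_0$ be their total number. For $\xi\in\C^{d_0}$ put
\[
\widehat f(\xi)=\sum_{\mu,e,n} f\prod_{v\text{ lattice}}e^{-(v-\xi_v)^2/r}\prod_{v\text{ counting}}\frac{\xi_v^{\,v}}{v!},\qquad
W_r(\xi)=\sum_v\Big(\frac{\kappa_v|\xi_v|^2}r+\re\beta_v\xi_v\Big).
\]
The weight depends on a large number $\kappa$. We take $(\kappa_v,\beta_v)=(2,0)$ for lattice variables, $(\kappa,g_a(-\ii\cZ))$ for $n_a$ with $a\le l$, and $(\kappa^2,0)$ for $n_a$ with $a>l$. We then perturb $\beta$ by an arbitrarily small amount.

A {\em phase point} is a pair $(x,\eta)\in\C^{d_0}\times\C^{d_0}$. Put $(\nu_v,\sigma_v)=(x_v+\eta_v/2,\,e^{\eta_v})$ for a lattice variable and $(\nu_v,\sigma_v)=(x_v\eta_v,\,\eta_v)$ for a counting variable.

\begin{lemma}[limits]\label{limits}
Let $\xi_r/r\to x$, and let $f_r$ be functions with $|\widehat f_r|\le Ce^{W_r-W_r(\xi_r)}$. Along a subsequence, $\widehat f_r(\xi_r+h)\to c\,e^{\eta\cdot h}$, where
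\begin{equation}\label{IR}
\eta_v=2\kappa_v\bar x_v+\beta_v .
\end{equation}
Call $c$ the limit of $f_r$. The shift $v\mapsto v+1$ multiplies the limit by $\sigma_v$, and multiplication by $e^{av/r}$ multiplies it by $e^{a\nu_v}$. For a counting variable, $f\mapsto\frac vrf(v-1)$ multiplies it by $x_v$.
\end{lemma}

{\it Proof.} Any limit is entire and bounded by $Ce^{\re\eta\cdot h}$, so Liouville's theorem applies. For a lattice variable the first two operations send $\widehat f$ to $\widehat f(\xi+1)$ and $e^{a\xi/r+a^2/4r}\widehat f(\xi+a/2)$. For a counting variable the three operations give $\widehat f{}'(\xi)$, $\widehat f(e^{a/r}\xi)$ and $\xi\widehat f(\xi)/r$. \qed

Thus each operator that we apply to $f$ has a value at a phase point. Left and right multiplication of $B$ by monomials give points $z,z'$ of the torus. By nondegeneracy, these determine the $\mu$-coordinates of $(x,\eta)$ up to countably many choices. Let $c_i$, $\sigma_i$, $y_i$, $\partial_i$ be the values of $\ii q^{e_i}$, of the shift of $e_i$, of $\zeta^{N_i}$, and of the shift of $N_i$. Since $f$ depends on $n$ only through the $N_i$, we consider only phase points with $\sigma_{n_a}=g_a(\partial)$. Then
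\[
y_i=\ee(2\partial_it_i),\qquad\text{where}\quad t_i=\sum_ax_{n_a}\frac{\partial g_a}{\partial(\partial_i)} .
\]
The operator $Q_n\mapsto(y-1)Q_{n-1}$ has the value $(y_i-1)/\partial_i$, an entire function of $(\partial_i,t_i)$.

If $Z_jX=q^aXZ_j$ for a monomial $X$, then $\Psi(Z_j)X=X\Psi(q^aZ_j)$. The exponent $a$ is even for a flip. It has the same parity on the six factors of one $Q$, and it is even there if $X$ is a monomial in the $Y$'s of that $Q$. This leads to the following {\em classical rule} for moving $X$ to the left end of the chain. Passing the $j$-th factor multiplies it by $(1-Z_j)^{-\varepsilon_j\lfloor a/2\rfloor}$, and passing a $Q$ with odd $a$ multiplies it also by $\sigma_i$. The rule expresses the $Z_j$ as rational functions of $(z,c,y,\sigma)$.

\begin{lemma}[depth]\label{depth}
Let $K$ be a large integer. For $p\in\Z$ define $f^{(p)}$ by replacing each $Z_j$ by $\zeta^{-\varepsilon_jK^{J-j}p}Z_j$. Then $g=\prod_j(1-Z_j)^{K^{J-j}}$ is a Laurent polynomial in $(z,c,y,\sigma)$, and for a monomial $\Theta$ of degree $d\ge1$ in the $\ee(\pm\theta_j)$ one has
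\[
f^{(p+1)}=H\,f^{(p)},\qquad f^{(p)}(\,\cdot\,;\Theta)=H_\Theta\,f^{(p-Cd)} .
\]
Here $H_\Theta$ is a Laurent polynomial of degree $O(d)$ in the operators corresponding to $z,z',c,y,\sigma$, with coefficients of total size $e^{O(d)}$, and $H$ is of the same kind with $d=1$. If $p=o(r)$, then $H\to g$, and $H_\Theta$ tends to $g^{Cd}$ times the classical value of $\Theta$.
\end{lemma}

{\it Proof.} Inserting $\ee(\pm\theta_j)$ either inserts some $Z_j^{\pm1}$ next to its factor, or multiplies some $Z_j$ by $\zeta^{\pm1}$, or shifts $\mu$. By \eqref{fe}, for $h\ge0$ the ratio $\Psi(\zeta^{-\varepsilon h}Z)^\varepsilon/\Psi(Z)^\varepsilon$ is a product of $h$ linear factors. Lowering $p$ by $d'$ frees $h_j=K^{J-j}d'$ such factors at position $j$. Work from right to left. A monomial of degree at most $h_j/C$ passes position $j$ and leaves there a polynomial of degree at most $2h_j$, after a shift of $e_i$ if its exponent is odd. For large $K$ the product has degree at most $h_{j-1}/C$, so we can continue. In the limit this procedure is the classical rule. \qed

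\begin{definition}
Let $\mathcal G$ be the set of phase points at which $g\ne0$, the classical rule transforms $z'$ into $z$, $\sigma_i^2=\prod(1-Z_j)^{-\varepsilon_j}$ over the six factors of the $i$-th $Q$, and $\partial_i=\prod(1-Z_j)$ over the last three. A {\em critical chain} is a point of $\mathcal G$ satisfying \eqref{IR}. Its {\em action} is
\begin{equation}\label{action}
\frac1{4\pi}\sum_j\varepsilon_jD(Z_j)+\sum_v\big(\kappa_v|x_v|^2-\re\nu_v\log|\sigma_v|\big)+\sum_{v\text{ lattice}}\tfrac14\re\eta_v^2 .
\end{equation}
\end{definition}

\begin{lemma}[no degenerate limits]\label{nondeg}
For almost every $\beta$, each compact set contains finitely many critical chains, and $g\ne0$ at every phase point where multiples of $f$ have a nonzero limit.
\end{lemma}

{\it Proof.} On $\mathcal G$, the values of $z$, $c_i$, $\partial_it_i$ and $x_{n_a}$ ($a\le l$) determine the point up to countably many choices. So the semianalytic set $\mathcal G$ has complex dimension at most $d_0$. Sard's theorem for the map $(x,\eta)\mapsto(\eta_v-2\kappa_v\bar x_v)$ gives the first claim.

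Suppose that a limit is nonzero. Any element of $\cA^+$ standing outside the $Q$'s can be moved to the left end by \eqref{R2}. So its value is a Laurent polynomial in $z$ whose coefficients are polynomials in the quantities $c,y,\sigma,(y-1)/\partial$ of the $Q$'s to its left. This determines $z'$ up to finitely many choices, and gives a value $\Gamma_i$ to the curve of the $i$-th $Q$. By \eqref{R0} and \eqref{R1},
\begin{equation}\label{rel}
\partial_i=1-c_iy_i\Gamma_i+c_i^2y_i^2,\qquad \sigma_i^{-2}=1+\big(c_i\Gamma_i-c_i^2(y_i+1)\big)(y_i-1)/\partial_i .
\end{equation}
We solve these equations from left to right, with $z$ and the $x_{n_a}$ ($a\le l$) free. If $\partial_i\ne0$, the $i$-th $Q$ adds the two parameters $c_i$ and $\partial_it_i$. If $\partial_i=0$, then $y_i=1$ and $c_i$ is a root of a quadratic, so it adds only $t_i$. Hence the solutions with some $\partial_i=0$ have dimension less than $d_0$.

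On the other solutions $g$ is an algebraic function of $(z,c,y)$. At $y=1$ we have $\sigma_i=\pm1$, so each junction only changes signs, and $g\neq0$ for generic $z,c$ on every branch. So the solutions with $g=0$ have dimension less than $d_0$. For almost every $\beta$ none of them satisfies \eqref{IR}. \qed

\begin{proposition}[growth of a chain]\label{growth}
For almost every $\beta$ the following holds. If $a\geq0$ bounds the actions of all critical chains, then $|\widehat f|\le e^{ra+o(r)+W_r}$.
\end{proposition}

{\it Proof.} Suppose that the bound fails by a factor $e^{2\delta R}$ along a sequence of levels $R$. Put $p_1=\lfloor R^{4/5}\rfloor$, fix a large $\lambda$ and a small $\epsilon$, and for $\epsilon R\le r\le R$ let
\[
\mathfrak M_r=\max_{0\le p\le p_1}\ \max_\xi\ |\widehat{f^{(p)}_r}(\xi)|\,e^{\lambda p-W_r(\xi)} .
\]
Since $|f^{(p)}|\le e^{C(r+|n|)}$, we have $\mathfrak M_r\le e^{Cr}$. So there is a largest $r'=r+8\le R$ with $\mathfrak M_{r'}\ge e^{8(a+\delta)}\mathfrak M_r$, and $\mathfrak M_{r'}\geq1$. Let $(p,\xi)$ attain $\mathfrak M_{r'}$. Then $\xi/r$ lies in a compact set independent of $\lambda$. Divide by $\widehat{f_{r'}^{(p)}}(\xi)$ and pass to the limits of Lem.\ref{limits}, at both levels and at all depths near $p$.

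The phase point is a critical chain. Indeed, if $p\to\infty$, then $f^{(p)}=Hf^{(p-1)}$ shows that $g\ne0$. If $p$ is bounded, the same relation shows that $f$ has a nonzero limit, so $g\ne0$ by Lem.\ref{nondeg}. In both cases Lem.\ref{depth} shows that at sufficient depth every insertion acts by its classical value, and this gives the equations of $\mathcal G$. If $p<p_1$, maximality gives $|g|\le e^{-\lambda}$. Only finitely many critical chains can occur, so for large $\lambda$ we have $p=p_1$.

Let $\ee(\theta_j^*)$ be the classical values of the insertions $\ee(\theta_j)$, and let $\nu$ be the value of $\ell/r$. Shifting a summation variable by $4$ and taking moduli gives the hypothesis of Prop.\ref{level}(3). Expand both sides of Prop.\ref{level}(1), at depth $p_1$, in Fourier series in $\theta$. A coefficient of degree $d$ is an integral of $G_r$ or $G_r'$ over a horizontal contour, against multiplications $e^{a'v/r}$ with $|a'|\le C|u|$. On a contour with $|\im u|=d^{1/3}/C$ it contributes $O(e^{-d^{4/3}/C})$. For $d\le p_1/C$ the insertion costs $e^{O(d)}$, by Lem.\ref{depth} and the formulas in the proof of Lem.\ref{limits}. The remaining terms contribute $e^{CR-R^{16/15}/C}$. So we may pass to the limit term by term.

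By Prop.\ref{level}(2), the two insertions act as $G'(\theta^*)$ and $G(\theta^*)\ee(-8\nu\cdot\theta^*)$. The scalars of Lem.\ref{baxter} change by $e^{O(N_i/r^2)}$, which acts as $1$. Changing a lattice kernel from level $r$ to $r'$ is convolution with a fixed Gaussian, and acts as $e^{2\eta_v^2}$. Finally $W_r(\xi)-W_{r'}(\xi)\to8\sum\kappa_v|x_v|^2$. By Prop.\ref{level}(3), $\limsup\frac18\log(\mathfrak M_{r'}/\mathfrak M_r)$ is at most \eqref{action}, hence at most $a$. This contradicts the choice of $r'$. \qed

\section{The volume of a chain}

\subsection{Quantitative rigidity}

The signed volume of four points of $\mathbb P^1$ extends by integration to a bounded cocycle on probability measures. So a sequence of flips has a volume whenever the lifts of the marked points are labeled $\rho$-equivariantly by such measures. A change of labels changes this volume by the volumes of two prisms, over the first and the last triangulation. These are uniformly bounded.

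For each $\rho$ choose reference labels which are visual measures of points of $\mathbb H^3$, smoothly in $\rho$ near $\rho_0$. Write $\varphi\rho$ for the representation reached after the flips of $\varphi$. Let $\vol(\rho)$ be the volume of these flips, plus that of the prism which restores the reference labels.

\begin{proposition}\label{rigid}
For each neighborhood $O$ of the character of $\rho_0$ there are $\alpha>0$ and a bounded function $\epsilon\geq0$, tending to $0$ at $\rho_0$, such that for all $\rho$ and $n$
\[
\sum_{j<n}\vol(\varphi^j\rho)\le nV-\alpha\,\#\{j<n:\varphi^j\rho\notin O\}+\epsilon(\rho)+\epsilon(\varphi^n\rho).
\]
\end{proposition}

{\it Proof.} Let $F=\pi_1S$ act on $\mathbb H^3$ through $\rho_0$. Label each cusp equivariantly by a fixed point of its stabilizer under $\rho$. By amenability \cite{Zim}, almost every $\xi\in\partial\mathbb H^3$ has a label $\nu(\xi)$, with $\nu$ measurable and equivariant. A partition of unity $(\phi_v)$ with labeled indices has the closed Whitney form
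\[
\sum\Vol(v_0,v_1,v_2,v_3)\,\phi_{v_0}\,d\phi_{v_1}\wedge d\phi_{v_2}\wedge d\phi_{v_3}.
\]
Let $\omega$ be this form for the barycentric coordinates of an ideal triangulation of $M$, made constant near the cusps. Do the same for the regular ideal tessellation, equivariantly under its symmetry lattice, with nonnegative density on each tetrahedron. Let $\bar\omega$ be the average of the resulting forms over all translates of the tessellation, labeled by $\nu$. Both forms descend to $F\backslash\mathbb H^3$. Linear interpolation of the partitions gives $\omega-\bar\omega=d\theta$ with $\theta$ uniformly bounded. The {\em deficit} $d\!\operatorname{vol}-\bar\omega$ is a positive average of the numbers $v_3-\Vol(\text{labels of a regular tetrahedron})\ge0$.

Integrate against a cutoff function of the fibration coordinate covering $n$ periods. Its gradient is integrable, because the fibers have finite area. The triangulation and the flips define homologous cycles on the set of cusps. Hence $\sum\vol(\varphi^j\rho)$ equals $nV$, minus the integrated deficit, plus a difference of bounded terms attached to the two ends. These terms have a limit as $\rho\to\rho_0$. Indeed the cusp labels converge. Also $\nu$ converges in measure to $\xi\mapsto\delta_\xi$, which is the only $\rho_0$-equivariant choice, since the geodesic flow of $F\backslash\mathbb H^3$ is ergodic \cite{Can}.

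It remains to find a compact set on which the deficit has integral at least some fixed positive number whenever $\rho\notin O$. We then sum over its translates; those which overlap the ends are absorbed in $\epsilon$. Suppose instead that the deficits of a sequence $\rho_j\notin O$ tend to zero on all compact sets. Conjugate so that $\int\nu_j(\xi)d\xi$ has its barycenter at the origin. For a translate $g$ of the tessellation, sample points $P_v$ independently from the measures $\nu_j(gv)$, where $v$ runs over the vertices. Pass to weak limits jointly with $g$. We get a map $\nu$, and for almost every $g$ a random family $(P_v)$ with marginals $\nu(gv)$. It is still pairwise independent, because $g\mapsto(gv,gv')$ is a submersion.

Before the limit, each tetrahedron is nearly regular and positively oriented with high probability. So almost surely either $P_v=hv$ for a M\"obius map $h$, or all the $P_v$ but at most one coincide. By independence the common value in the second case has an atomic law, and each of its atoms has probability $p$ with $p=p^2$. If the first case holds almost surely, then $P_{v'}\to P_v$ as $v'\to v$, and independence makes $h$ deterministic. Averages of a bounded function over $g$-translates of equidistributing sets of vertices converge to its integral, in measure in $g$. So $\nu$ is almost everywhere either a constant point mass, which the normalization excludes, or a M\"obius map. In the latter case equivariance gives $\rho_j\to\rho_0$ up to conjugacy, a contradiction. \qed

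We also use the following known fact.

\begin{lemma}[hyperbolicity]\label{hyp}
At a lift of $\rho_0$ the character variety is smooth and the boundary traces form a submersion. On the tangent space of its fiber, $\varphi$ has no eigenvalue of modulus one.
\end{lemma}

For closed surfaces this is due to Kapovich \cite{Kap}. In our case an eigenvalue $\lambda$ gives a nonzero class in $H^1(M;\mathrm{Ad}\otimes\lambda)$ which vanishes on $\partial S$. For $\lambda=1$ this is excluded by infinitesimal rigidity relative to a peripheral curve in each cusp, and for other $|\lambda|=1$ by the vanishing of unitarily twisted cohomology; see \cite{BDHP}.

\subsection{The bound on the action}

\begin{proposition}\label{classical}
There is $k$ with the following property. For every $\epsilon>0$, all large $\kappa$, and small enough perturbations of $\beta$, every critical chain has action at most $m(kV/4\pi+\epsilon/\kappa)+C$, with $C$ independent of $m$.
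\end{proposition}

{\it Proof.} {\em One Baxter operator.} Let $v_1,v_2$ be the vectors at the two vertices of the annulus around $\gamma$. Add a vertex $v_2'=(1-c\gamma)v_2$ behind the side $b_2$, and flip $b_2,\lambda_0,\lambda_1$ in turn. By the Ptolemy relations the shapes are
\[
Z_1=cY_1,\qquad Z_2=cY_2/(1-Z_1),\qquad Z_3=cY_3/(1-Z_2),
\]
which are the first three factors of $Q$. Cone this solid torus to a fixed point of $\gamma$. Its volume is the cone on the new annulus, minus the cone on the old one, plus $D(cx)+D(c/x)$, where $x^{\pm1}$ are the eigenvalues of $\gamma$. The last three factors undo the same move with $cy$ for $c$. So \eqref{rel} holds on $\mathcal G$, and $Q$ twists the representation along $\gamma$ by
\[
\sigma h\in SL_2(\C),\qquad h=(1-cy\gamma)^{-1}(1-c\gamma)=1+\tfrac{y-1}\partial\,c\,(\gamma-cy).
\]
Since $h$ fixes the apex, the volume formula persists after we change to visual labels.

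{\em One junction.} With reference labels, $\sum\varepsilon_jD(Z_j)$ is the sum of $\vol$ over the $mk$ steps, plus a bounded term for each junction, plus a bounded error. Up to the perturbation of $\beta$, a lattice variable contributes at most $-|\eta_v|^2/8$ to \eqref{action}. With $b=\sigma_v-\beta_v$, a counting variable contributes
\[
\frac{|b|^2-2\re(\bar b\sigma_v)\log|\sigma_v|}{4\kappa_v}\le\frac{\min(C|b|,\ C-|\sigma_v|^2)}{\kappa_v}.
\]
Call a junction {\em large} if its variables contribute less than $-C_1$, for a constant $C_1$ chosen below. At any other junction the lattice coordinates $\eta$ are bounded and $|\partial_i|^{4s}\le C\kappa$. So $\partial_it_i$ is bounded and $t_i=O(\kappa^{-1/4s})$.

Suppose that such a junction starts in a given compact set of representations. Then \eqref{rel} shows successively that all its $\partial_i$ are bounded, so $t=\sum|t_i|=O(1/\kappa)$. It moves the $PSL_2(\C)$-representation by $O(t)$, preserves the boundary traces up to sign, and has volume $o(1)$ as $\kappa\to\infty$. Near $\rho_0$ we have $\ii x^{\pm1}\ne1$, so there its volume is $O(t)$ if $|\eta|$ is small. If $|\eta|<\delta$ and the junction starts in the $\delta$-neighborhood $O_\delta$ of $\rho_0$, then $\sigma_i$ and $c_i$ are within $C\delta$ of $1$ and $\ii$. In this case $\partial$ is within $C\delta$ of $-\ii\cZ$, so $t$ and the contribution of the counting variables are at most $C\delta/\kappa$. If $|\eta|\geq\delta$, the term $-|\eta|^2/8$ absorbs any error $o(1)$.

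{\em Chains without large junctions.} By Lem.\ref{hyp} there is a neighborhood $O$ of $\rho_0$ in which any part of the chain is shadowed by a true orbit. The sum of the distances is at most $C\sum t$, and each distance is $O(1/\kappa)$. Take $\alpha$ and $\epsilon(\cdot)$ from Prop.\ref{rigid} for a slightly smaller neighborhood. Choose a still smaller $O'$ near whose closure $\epsilon(\cdot)\le\alpha/10$. An {\em excursion} is a part of the chain between consecutive visits to $O'$ which leaves $O$. The parts between excursions are {\em stays}. We measure the action in units of volume, multiplying it by $4\pi$.

Apply Prop.\ref{rigid} for $O'$ between the junctions of an excursion of length $n$. Its action is at most $n(V-\alpha')+C(n/k+1)$ for some $\alpha'>0$. Fix $k$ and $n_0$ so that this is at most $nV-\alpha$ for $n\ge n_0$. An excursion with $n<n_0$ remains in a compact set, so it is $o(1)$-close to a true orbit. For large $\kappa$ its action is therefore at most $nV-3\alpha/4$.

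To the orbit shadowing a stay, apply a convex combination of the inequality with constant $\alpha$ and the one for $O_{\delta/2}$, with a small weight on the latter. Its volume is at most $nV+\alpha/2$, minus a positive constant for each time outside $O_{\delta/2}$. For large $\kappa$ this loss absorbs the junctions that start outside $O_\delta$. So a stay has action at most $nV+\alpha/2$, plus $C\delta/\kappa$ per junction.

Stays and excursions alternate. So a chain of length $n$ without large junctions has action at most $nV+C_2$, plus $C\delta/\kappa$ per junction. The constant $C_2$ comes from the two ends and does not depend on $C_1$. Choose $C_1$ so that each large junction pays for $C_2$ and for its own volume. Cut a general chain at its large junctions, and take $\delta$ small. \qed

\section{Localization of twisted traces}

\subsection{From the quantum torus to the quantum representations}

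\begin{lemma}\label{transfer}
For each $d$ there is a finite set of generic $\chi$, independent of $r$, with the following property. If $a\in\cA$ has degree at most $dr$ in $\T$, then the spectral radius of $\pi_\bc(a)$ is at most $r^{C}$ times the largest coefficient of $a$ in these algebras $\T_\chi$.
\end{lemma}

{\it Proof.} The Chebyshev--Frobenius map embeds the ring $\mathcal O$ of the character variety $\mathcal X$ in the center of $\cA$, compatibly with $X^\mu\mapsto X^{r\mu}$, and $\cA$ is finite over $\mathcal O$ \cite{BW,LP,AF}. This gives a dominant map from the torus of central characters $\chi$ to $\mathcal X$. The variety $\mathcal Y=\operatorname{Spec}\mathcal O[a]$ is irreducible and finite over $\mathcal X$. Every eigenvalue of $\pi_\bc(a)$ is a value of $a$ on $\mathcal Y$ above the trivial character.

Apply the maximum principle on a polydisc of a Noether normalization of $\mathcal X$. It bounds these values by the values above a compact set, which can be chosen in any nonempty Zariski open set, independently of $a$ and $r$. We choose it where the map from the torus is a fibration. Above a generic point of $\mathcal X$, every value of $a$ is an eigenvalue in some $\T_\chi$ with $\chi$ in the fiber. These eigenvalues are constant on the components of the fiber. So it suffices to bound $a$ in $\T_\chi$ for $\chi$ in a fixed compact set. Up to bounded rescaling, its coefficients there are Laurent polynomials in $\chi$ of degree at most $d+C$. Finitely many generic values control them. \qed

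Let $b_a=g_a(\gamma)-g_a(\cZ)\in\cA$ for $a\le l$, with ordered monomials. A {\em word of type $(d,n)$} is a product of $d$ letters $\gamma_i$ and $b_a$, of which $n$ are $b$'s.

\begin{lemma}[words from junctions]\label{words}
There is $C$ such that the following holds for small $\delta$, large $\kappa$, and $\epsilon=\delta^2/\kappa$. Let $f$ be a linear form on $\cA$ for which the transform of $f(U(\cdot,\cdot))$ is bounded by $e^{W_r}$. Then $|f(w)|\le C^{d+1}\delta^n$ for every word of type $(d,n)$ with $d\le\epsilon r$.
\end{lemma}

{\it Proof.} For a polynomial $P$ with Taylor coefficients $P_{z,\alpha}$ at $z$, put $\|P\|=\sum_{z\in\cZ}\sum_\alpha|P_{z,\alpha}|\delta^{|\alpha|}$.

{\em Ordering.} By Lem.\ref{gens}, $[\gamma_j,\gamma_i]$ is $r^{-1}$ times a bounded combination of words of degree at most $\deg\gamma_i+\deg\gamma_j$. Sort a word $u$ in the $\gamma_i$ by moving the letters $\gamma_1$ to the left one at a time, then the letters $\gamma_2$, and so on. This gives $u=\operatorname{ord}(u)+E(u)$, where $E(u)$ is the sum of the commutator terms. Give a word with $j$ inversions the weight $e^{j/\epsilon r}$. The $j$-th commutator term from the end has at most $j+C\epsilon r$ inversions, so $E$ has norm at most $C\epsilon$. Hence $w=P(\gamma)$ for the ordered polynomial $P=\sum_j\operatorname{ord}(E^jw)$ of degree at most $Cd$. The $j$-th term has coefficients of total size at most $C^d(C\epsilon)^j$.

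The maps $\operatorname{ord}$ and $E$ are given by the same formulas after the letters are translated by constants, and $E$ removes two letters. So the $j$-th term vanishes to order $n-2j$ on $\cZ$. Therefore $\|P\|\le C^{d+1}\delta^n$.

{\em Change of basis.} In one variable, let $c^j\partial^N$ stand for $\sum_ee^{-e^2/r}(\ii q^e)^jQ_N(\ii q^e)$. By \eqref{R0}, multiplication by $\gamma$ is $cy+c^{-1}(1-\partial)y^{-1}$, where $y$ is the substitution $\partial\mapsto\zeta\partial$. Use the Taylor norm at $(c,\partial)=(\ii,-\ii z)$. In degrees at most $C\epsilon r$ the norm of $y^{\pm1}-1$ is at most $C\epsilon/\delta$, so that of $\gamma-z$ is at most $C\delta$. Thus $w$ is represented by a Laurent polynomial $\widetilde P(c,\partial)$ with coefficients of total size at most $C^{d+1}$ and with $\|\widetilde P\|\le C^{d+1}\delta^n$.

{\em Cauchy estimates.} The hypothesis, on circles of radius $Cd/\delta$, gives
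\[
\Big|f\Big(c^{-j}(c-\ii)^\alpha\,\partial^{\alpha'}\prod_{a\le l}\big(g_a(\partial)-g_a(-\ii\cZ)\big)^{\alpha''_a}\Big)\Big|\le C^{d+1}\delta^{|\alpha|+|\alpha''|}
\]
for $\alpha'\in\{0,1\}^s$ and exponents at most $Cd$. (For the variables $n_a$ with $a>l$ we use unit circles.) Let $\cZ'$ consist of all sign changes of a point of $\cZ$. A polynomial of degree $O(d)$ can be expanded in these monomials using only the squares among the $g_a$. So its value under $f$ is at most $C^{d+1}$ times its Taylor norm on $\cZ'$. Choose a polynomial $h$ equal to $0$ on $-\ii\cZ$ and to $1$ on the rest of $-\ii\cZ'$. The binomial theorem gives $1=h^dP_1+(1-h)^dP_2$. The Taylor norm of $\widetilde P(1-h)^dP_2$ on $\cZ'$ is at most $C^{d+1}\delta^n$. The polynomial $h^d$ is a combination of products of $d$ factors $g_a-g_a(-\ii\cZ)$. So both parts of $\widetilde P$ satisfy the bound. \qed

\begin{proposition}[spectral radius]\label{radius}
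There is $C$ such that for every $\delta>0$, all small $\epsilon>0$ and all large $r$ the following holds. For each coloring $\bc$ and each word $w$ of type $(d,n)$ with $d\le\epsilon r$, the spectral radius of $\pi_\bc(w)\Lambda$ is at most $e^{r(V/4\pi+\epsilon)}C^d\delta^n$.
\end{proposition}

{\it Proof.} Take $k$ from Prop.\ref{classical}. Then $(\pi_\bc(w)\Lambda)^k=\pi_\bc(U)\Lambda^k$ with $U=w\,\varphi(w)\cdots\varphi^{k-1}(w)$. This is a combination of words of type $(d',n)$, $d'\le Cd$, with coefficients of total size at most $C^d$. Take $\kappa=\delta^2/C\epsilon$, so that the error per junction in Prop.\ref{classical} is $o(\epsilon)$. Apply Prop.\ref{growth}, then Fourier inversion in $\mu$, then Lem.\ref{words} at each junction. The chain $B$ with $U$ at every junction has coefficients at most
\[
e^{Cr}\,\Upsilon^m,\qquad \Upsilon=e^{r(kV/4\pi+\epsilon/2)}C^d\delta^n,
\]
for large $r$, with $C$ independent of $m$.

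Let $*$ be the antilinear anti-automorphism of $\T$ fixing Weyl ordered monomials. It fixes multicurves, so it induces the adjoint on $H_\bc$. Let $a_m$ be the left side of \eqref{chain} with $U$ on the left and $U^*$ on the right at every stage. Then $\pi_\bc(a_m)=\mathsf W\pi_\bc(a)\mathsf W^*$ for $\mathsf W=(\pi_\bc(U)\Lambda^k)^m$. By \eqref{fe}, each flip satisfies $\Psi(Z)^*=r^{O(1)}\Psi(Z)^{-1}$, where the left side comes from $\T_{\bar\chi}$. So $a_m=r^{O(1)}B\iota(a)B^*$.

The space $\bigoplus_\bc\operatorname{End}H_\bc$ is the TQFT space of the double of $S$. The admissible colorings of a spine of $S$ form a basis of it, orthogonal for a weighted sum of the trace forms, with norms $e^{O(r)}$ \cite{BHMV}. They are elements of $\cA$ of degree $O(r)$. Their coefficients in $\T$ are $e^{O(r)}$. Indeed these are given by the state sum of the quantum trace \cite{BW0}, in which a Jones--Wenzl idempotent enters through inverse quantum binomials, of size $e^{O(r)}$. By Lem.\ref{transfer}, the matrix of $O\mapsto\mathsf WO\mathsf W^*$ in this basis has entries at most $e^{Cr}\Upsilon^{2m}$. Take $2km$-th roots of its spectral radius, with $m$ large. \qed

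\subsection{Removing an insertion}

Let $\bar S$ be $S$ with its boundary capped off, and let $\mathsf H$ be the group of $\varphi$-coinvariants of $H_1(\bar S;\Z/2)$. It grades $\cA$.

\begin{proposition}\label{remove}
Let $a$ be a multicurve with zero class in $\mathsf H$. There are $C,\epsilon>0$ such that for all $\bc$ and all large $r$
\[
|\tau_\bc(a)|\le C|\tau_\bc(1)|+Ce^{r(V/4\pi-\epsilon)} .
\]
\end{proposition}

{\it Proof.} The boundary curves $p_v$ act on $H_\bc$ by scalars in $[-2,2]$. By compactness we may assume that these converge to numbers $p_v^0$. In the commutative algebra at $A=1$, let $I$ be the ideal generated by the $b_a$, which is the ideal of $\cZ$. Let $I'$ be generated by the $\gamma_i-\varphi\gamma_i$ and the $p_v-p_v^0$. By Lem.\ref{hyp}, each zero of $I'$ in $\cZ$ is isolated and reduced, so $I\subset I'+I^2$. Two such zeros differ by a character of $\mathsf H$. So every element of class zero lies in $\C+I'+I$.

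Let $\tau$ be $\tau_\bc$ on elements of class zero, and zero on the other classes. It is again a twisted trace. Choose $K$ large, then $\delta$ small, then $\epsilon$ small. Let $\mathfrak M$ be the maximum of $|\tau(w)|/(\delta^nK^{d-n})$ over words of type $(d,n)$ with $d\le\epsilon r$, and let $w$ attain it. If $d\ge\epsilon r/2$, then Prop.\ref{radius} with $\delta/K$ for $\delta$ gives $\mathfrak M\le e^{r(V/4\pi-\epsilon)}$.

Suppose that $d<\epsilon r/2$ and $\mathfrak M>0$. Moving a letter across the word produces at most $\epsilon r$ commutators of size $O(1/r)$. So, up to errors $C_{K,\delta}\,\epsilon|\tau(w)|$, we can reorder a bounded number of letters. By the twisted trace property we can also discard bounded elements of $I'$. If $w$ contained a letter $b_a$, the inclusion $I\subset I'+I^2$ would give $|\tau(w)|\le(C_K\delta+C_{K,\delta}\epsilon)|\tau(w)|$, which is impossible. If it contained $\gamma_i$ twice, we would get a contradiction in the same way, because $\gamma_i^2$ is a letter $b_a$ plus a constant much smaller than $K^2$. So $w$ is a product of distinct $\gamma_i$, of class zero. Then $w\in\C+I'+I$ gives $\mathfrak M\le C|\tau(1)|+\mathfrak M/2$. In both cases we conclude from $|\tau(a)|\le C\mathfrak M$. \qed

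\section{A lower bound with insertions}

\subsection{The difference equations of the state sum}

Subdivide the Epstein--Penner decomposition \cite{EP} of $M$ into an ideal triangulation, inserting flat tetrahedra if necessary. Its dihedral angles are nonnegative, they sum to $2\pi$ around each edge, and the volumes sum to $V$. For even colors $a_e$ of the edges put $n_e=a_e+1$ and $y_e=q^{n_e}$, and write $\{m\}=2\sin(2\pi m/r)$. In a tetrahedron let $T_1,\dots,T_4$ be the half-sums of the colors of the faces, and $P_1,P_2,P_3$ those of the quadrilaterals. Put
\[
R=\sum_z\frac{(-1)^z\{z+1\}!}{\prod_i\{z-T_i\}!\prod_j\{P_j-z\}!},\qquad
J_\emptyset=\prod_{\text{faces}}\frac{(-1)^T\{T-a\}!\{T-b\}!\{T-c\}!}{\{T+1\}!}\prod_{\text{tetrahedra}}R
\]
for admissible colorings, and $J_\emptyset=0$ for the others.

In the double $DM$, each truncated tetrahedron doubles to a handlebody, the exterior of a tetrahedral graph. Its six meridians $x_e$ are the doubled edges, and they act on the evaluation of the colored graph by $-(y_e+y_e^{-1})$. The skein module of the handlebody is spanned over $\C(A)[x_e]$ by $1$ and one more curve $t$. For the character ring of the free group of rank three this is classical, compatibly with the filtration by length, and it lifts by Nakayama's lemma.

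Let $R_t$ be $R$ with $t$ inserted. Let $J=(J_I)$ be the column vector obtained by inserting $t$ in each set $I$ of tetrahedra. The surgery description of $DM$ \cite{BP,BDKY} gives, for every polynomial $p$,
\begin{equation}\label{RT}
RT_r(DM,\,p(x)t^I)=r^{O(1)}\sum_n\prod_e\{n_e\}\ p(-y-y^{-1})\,J_I(n).
\end{equation}
A {\em wall} is a binomial $y_e^2-A^j$, or $y_ay_b^{\pm1}y_c^{\pm1}-A^j$ for the edges $a,b,c$ of a face. Let $\mathsf G$ be the group of sign changes of the $y_e$ that are even on every face. It also acts on the $t$'s, through their classes mod $2$.

\begin{lemma}\label{system}
One has $J(n+2e)=M_e(y)J(n)$ wherever a fixed product of walls is nonzero. The matrices $M_e^{\pm1}$ are defined over $\C(A)$, have only walls as denominators, and form a compatible system. The system is invariant under $\mathsf G$ and under each reflection $n_e\mapsto-n_e$. For one tetrahedron with six independent colors, $R$ and $R_t$ form a basis over $\C(A,y)$ of the span of all shifts of $R$.
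\end{lemma}

{\it Proof.} We work at generic $A$. Let $\widetilde R_u$ be the evaluation of the tetrahedral graph with a skein $u$, divided by the square roots of the four theta graphs. Let $f,f'$ be the faces containing $e$, and let $e^*$ be the curve dual to $x_e$ in the four-holed sphere around $e$. It acts by the three-term formula \cite{MP}
\[
\widetilde R_{e^*u}(n)=\sum_\pm\frac{X_f(n_e\pm1)X_{f'}(n_e\pm1)}{\{n_e\}\{n_e\pm1\}}\widetilde R_u(n\pm2e)+(\text{rational})\,\widetilde R_u(n).
\]
Up to a constant sign, $X_f(m)^2=\prod_{\pm,\pm}\{(m\pm n_b\pm n_c)/2\}$, where $b,c$ are the other edges of $f$. Multiplying $u$ by a quadratic polynomial in $x_e$ kills two of the three terms. This expresses $X_fX_{f'}\widetilde R_u(n\pm2e)$ through skeins, with wall denominators. The reflection of $n_e$ exchanges the two formulas. The other reflections and $\mathsf G$ preserve them. In the product over the tetrahedra each $X_f$ occurs twice, so the square roots disappear. The other shifts are obtained in the same way from the curves that follow the cycles of the graph.

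For the empty skein, $e^*$ is the meridian of the opposite edge, and we get the recurrence of the $6j$-symbol. If the ratio of consecutive values were rational, the characteristic equation at $A=1$ would have a root in $\C(y)$. But its discriminant is the Gram determinant of the tetrahedron, up to a square, and this is not a square. So the span has rank two. In particular the local matrices are unique and compatible, and so are their tensor products. \qed

\subsection{The dual solution}

Let $S_b$ be the double sine function with $b^2=2/r$, and put $\mathsf s(m)=S_b(bm)/b$. Then $\mathsf s(m+1)=\{m\}\mathsf s(m)$ and $\mathsf s(1)=1$. With $P_4=r-2$, and for $\re n_e=r/2+O(1)$, define
\[
R^\vee(n)=\int\prod_{i=1}^4\mathsf s(z-T_i)\prod_{j=1}^4\mathsf s(P_j-z+1)\,dz
\]
over a vertical line between the $T_i$ and the $P_j$. After division by $\prod_{i,j}\mathsf s(P_j-T_i+1)^{1/2}$ this is the $b$-$6j$ symbol, which is invariant under each reflection $n_e\mapsto r-n_e$ \cite{TV}. Write $l_e=2\pi\im n_e/r$.

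\begin{lemma}[decay]\label{decay}
If $\theta_e$ are the dihedral angles of a possibly flat ideal tetrahedron, then
\[
|R^\vee(n)|\le r^Ce^{C|l|}\exp\Big(-\frac r{2\pi}\Big(\Vol(\theta)+\frac12\sum_e\theta_e|l_e|\Big)\Big).
\]
\end{lemma}

{\it Proof.} Let $\mathrm L$ be the Lobachevsky function. For $1\le\re m\le r/4+O(1)$,
\[
\log|\mathsf s(m)|=-\tfrac r{2\pi}\re\mathrm L(2\pi m/r)+O(\log r+|\im m|/r).
\]
Indeed $|\mathsf s|$ is constant on $\re m=r/4+1/2$. The functional equation gives the estimate on the integer translates of this line, and the three lines theorem gives it in between. In particular the normalizing factor has modulus $r^{O(1)}e^{O(|l|)}$, so we may assume $l_e\ge0$.

For $0\le\beta\le\pi/2$ and $|p|\le\pi/2-\beta$,
\begin{equation}\label{legendre}
\re\mathrm L(\beta+\ii x)\ge px+\tfrac12\Vol(2\beta,\tfrac\pi2-\beta+p,\tfrac\pi2-\beta-p).
\end{equation}
To see this, note that the left side is convex in $x$, with slope $p$ where $\tan p=\cot\beta\tanh x$. Differentiation shows that the right side is the tangent line.

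Let $\theta_j$ be the angle at the edges missed by the $j$-th quadrilateral. Let $\delta$ be the Brocard angle of the triangle with angles $\theta_j$, with $\delta=0$ in the flat case. Take the contour $2\pi\re z/r=2\pi-\delta/2$, moved by $O(1/r)$ if $\delta=0$. Apply \eqref{legendre} to the eight factors, with $x$ the imaginary part of $2\pi(z-T_i)/r$ or $2\pi(z-P_j)/r$. Use the slope $\delta/2$ for each $T_i$, the slope $\theta_j-\pi/2-\delta/2$ for $P_j$ with $j\le3$, and the slope $\pi/2-\delta/2$ for $P_4$. The slopes sum to zero, the linear terms sum to $\frac12\sum\theta_el_e$, and the constants sum to
\[
\tfrac12\sum_{j=1}^3\Vol(\delta,\theta_j-\delta,\pi-\theta_j)=\Vol(\theta).
\]
The last equality is a $2$--$3$ move. The Brocard point cuts the triangle into three triangles with these angles, and together with the three vertices it spans a second tetrahedron with angles $\theta_j$. For $|\im z|\geq Cr(1+|l|)$ the integrand decays exponentially, and the claim follows. \qed

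\begin{lemma}[dual solution]\label{dual}
On any tube $C_0\le\re n_e-r/2\le C_0'$ with $C_0$ large, there is a holomorphic row vector $J^\vee$ such that $J^\vee(n+2e)M_e(y)=J^\vee(n)$, $J^\vee J=1$ at odd integer points, and
\[
|J^\vee(n)|\le r^Ce^{C|l|}\exp\Big(-\frac r{2\pi}\Big(V+\pi\sum_e|l_e|\Big)\Big).
\]
\end{lemma}

{\it Proof.} Consider one tetrahedron. Let $\phi(z)$ be the summand of $R$ times $\{z-T_1\}\{z-T_2\}$, and let $\phi^\vee(z)$ be the integrand of $R^\vee$ times $\{z-T_3\}\{z-T_4\}$. Since $(-1)^z\{z+1\}!\{r-2-z\}!=\pm r$ is independent of $z$, we have $\phi\phi^\vee=\pm r$ at integers near the contour. Put $(z_1,\dots,z_4)=(T_1,T_2,T_3-1,T_4-1)$ and $\operatorname{ct}z=\cot(2\pi z/r)$. Then
\[
\frac{\phi(z+1)}{\phi(z)}=\frac{\phi^\vee(z)}{\phi^\vee(z+1)}=\prod_i\frac{\{z-P_i\}}{\{z-z_i\}}=1+\sum_ic_i\operatorname{ct}(z-z_i),\qquad\sum_ic_i=0 .
\]
For $K(z,z')=\phi(z)\phi^\vee(z')\operatorname{ct}(z-z')$ the addition formula gives
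\begin{equation}\label{green}
K(z+1,z'+1)-K(z,z')=-\sum_ic_i\,\phi(z)\operatorname{ct}(z-z_i)\cdot\phi^\vee(z'+1)\operatorname{ct}(z'-z_i).
\end{equation}
Sum over $z$ and integrate over $z'$. The left side gives one residue, a constant of modulus $r^2$. On the right, the combination $\sum c_i\operatorname{ct}(\cdot-z_i)$ telescopes in each variable. So we may subtract $\operatorname{ct}(\cdot-z_1)$ in both factors. The result is $-\sum_{i\ge2}c_iE_iE_i^\vee$, where $E_i$ and $E_i^\vee$ are rational multiples of shifts of $R$ and $R^\vee$. Writing the $E_i$ in the basis $R,R_t$ defines a row vector.

This row vector is invariant under the shifts. Indeed, $n\mapsto n+2e$ changes $K$ by a kernel without a pole at $z=z'$, which is a finite sum of products. So it changes \eqref{green} by terms that telescope in $z$ or in $z'$. This is an identity of rational functions. Sum it over $z$ for generic $A$ and compare the coefficients of $R$ and $R_t$; then specialize $A$ and integrate over $z'$.

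The poles of the row vector lie on an algebraic hypersurface of bounded degree. No wall of the system vanishes for $C_0\le\re n_e-r/2\le r/100$, so there the polar set is invariant under shifts. For large $r$ it is therefore empty. By the maximum principle on unit polydiscs, the denominators cost at most $r^Ce^{C|l|}$.

Take the tensor product over the tetrahedra, divide by $\prod_{j=1}^4\mathsf s(P_j-T+1)$ for each face, and normalize. At integers this divisor is the face factor of $J$ times $\pm r$. The bound follows from Lem.\ref{decay}. \qed

\subsection{The Wronskian}

\begin{proposition}\label{wronski}
There are finitely many links $L_j\subset DM$, each of whose two halves is zero in $H_1(M,\partial M;\Z/2)$, such that $\max_j|RT_r(DM,L_j)|\ge r^{-C}e^{rV/2\pi}$.
\end{proposition}

{\it Proof.} Number the edges $1,\dots,E$. On matrices $P(y,y')$ define commuting operators $T_eP=M_e(y')^{-1}P^eM_e(y)$, where $P^e$ is $P$ with $y_e$ and $y_e'$ multiplied by $\zeta$. Thus $T_e$ shifts both $n$ and $n'$ in $J^\vee(n')PJ(n)$. Let $d$ be the Koszul differential of the $T_e-1$. The functions $u_e=y_e/y_e'-1$ are invariant, and they form a regular sequence.

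Let $g$ be the product of the walls with $|j|\le N$, taken with multiplicities $C(N-|j|)$, and of $\prod_e\prod_{|j|\le N'}(y_e-q^j)(y_e^{-1}-q^j)$. The $0$-cochain $P_E=g(y)/g(y')\cdot\mathrm{Id}$ is a cocycle modulo $u_1,\dots,u_E$. Define $P_{E-1},\dots,P_0$ by
\[
dP_j\equiv u_jP_{j-1}\pmod{u_1,\dots,u_{j-1}} .
\]
Each step lowers $N$ and $N'$ by a bounded amount. Choose $N$ large, and then $N'$ much larger. All entries are then Laurent polynomials in $y$, divisible by the product of walls in Lem.\ref{system}. On a tube as in Lem.\ref{dual} their coefficients are holomorphic in $n'$ and at most $r^Ce^{-(N'-C)|l|}$, where the constant in the exponent does not depend on $N'$.

Let $\widetilde J$ be an image of $J$ under reflections and $\mathsf G$, and let $\sigma\in\{0,1\}^E$. Let $\mathcal I_j$ be obtained from $e^{\pi\ii\sigma\cdot n'}J^\vee(n')P_j\widetilde J(n)$, using the component of $P_j$ with index $\{j+1,\dots,E\}$, as follows. For $e>j$, sum over $n_e$ and integrate $n_e'$ over a vertical line in the tube which avoids $\frac12\Z$. For $e\le j$, sum over the points with $n_e'\equiv n_e$ modulo $r$ between this line and its translate by $2$. In $dP_j/u_j$ the terms with $T_e-1$, $e>j$, contribute nothing, and the term with $T_j-1$ contributes the residue at $u_j=0$. So $\mathcal I_{j-1}=\pm r\,\mathcal I_j$, and $\mathcal I_0=\pm r^E\mathcal I_E$.

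Sum this identity over all $\widetilde J$, with the sign by which the symmetry acts on $\prod_e(y_e-y_e^{-1})$. If the symmetry involves a nontrivial element of $\mathsf G$, then $\mathcal I_E=0$. Indeed some face then has two colors near $0$ or $r$ and one near $r/2$, which is inadmissible. The reflection in a set $w$ of edges changes the parity of $n_e'$ exactly for $e\in w$, because $r$ is odd. So, up to a common sign, the sum of the $\mathcal I_E$ is $\sum_w(-1)^{\sigma\cdot w}I_w$, with $I_w$ independent of $\sigma$ and $|I_\emptyset|=1$. For some $\sigma$ it has modulus at least $1$.

In the sum of the $\mathcal I_0$, the matrix $P_0$ is symmetrized in $y$. It becomes $\prod_e\{n_e\}$ times a combination of finitely many $\mathsf G$-invariant monomials in the $x_e$ and the $t$'s. By \eqref{RT} this sum is a combination of invariants $RT_r(DM,L_j)$. Invariance under $\mathsf G$ is the stated homological condition. The coefficients are integrals of $J^\vee$. Since $|e^{\pi\ii\sigma\cdot n'}|\le e^{r\sum|l_e|/2}$, Lem.\ref{dual} bounds them by $r^Ce^{-rV/2\pi}$. \qed

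\begin{corollary}\label{lower}
There are finitely many multicurves $a_j$ of class zero in $\mathsf H$ such that $\max_{j,\bc}|\tau_\bc(a_j)|\ge r^{-C}e^{rV/4\pi}$.
\end{corollary}

{\it Proof.} The two projectors of $c\otimes1$ onto $c\pm1$ are linear in the double braiding, with coefficients $O(r)$. Consider a line with boundedly many $1$-colored legs, whose color changes by $\pm1$ at each leg and returns to $c$. It is therefore a combination of a bounded list of tangles beside a line of constant color $c$, with coefficients at most $r^C$.

Cut $DM$ along $\partial M$ and use the standard bases of the spaces of marked tori \cite{BHMV}. This bounds $|RT_r(DM,L_j)|$ by $r^C\max|Z_\bc(L')|^2$. Here $Z_\bc$ is the invariant of the mapping torus of $\bar S$ with cores colored by $\bc$. The link $L'$ runs over a finite list, and mod $2$ it is homologous to a sum of cores. Adding a loop parallel to a core acts on the colors $0,\dots,r-2$ by the adjacency matrix of a path. As $r-1$ is even, this matrix has an inverse with entries $0,\pm1$. So we may assume that $L'$ is null-homologous mod $2$.

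Then $L'$ meets a fiber in an even number of points. Slide these next to one core, and fuse the strands with it outside a slab containing the rest of $L'$. Apply the first paragraph to the core inside the slab. This writes $Z_\bc(L')$ as a combination of traces $\tau_{\bc'}(a)$ with coefficients at most $r^C$, where $a$ runs over a finite list of multicurves of class zero in $\mathsf H$. \qed

\section{The volume conjecture}

\begin{theorem}[main result]\label{main}
Let $\varphi$ be a pseudo-Anosov mapping class of a compact connected oriented surface with nonempty boundary, fixing the boundary, and let $M$ be its mapping torus. As $r\to\infty$ through odd integers,
\[
r^{-C}e^{r\Vol(M)/2\pi}\le TV_r(M;e^{2\pi\ii/r})\le e^{r\Vol(M)/2\pi+o(r)} .
\]
In particular $M$ satisfies the Chen--Yang conjecture \eqref{CY}. The maxima over $\bc$ of $|\Tr\Lambda_\bc|$ and of the spectral radius of $\Lambda_\bc$ are both $e^{r\Vol(M)/4\pi+o(r)}$.
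\end{theorem}

{\it Proof.} Prop.\ref{radius} for the empty word bounds the spectral radii, and hence the traces, from above. Cor.\ref{lower} and Prop.\ref{remove} give $\max_\bc|\tau_\bc(1)|\ge r^{-C}e^{rV/4\pi}$. Since $\dim H_\bc\le r^C$, the same lower bound holds for the largest spectral radius. Now apply \eqref{TVtr}. \qed

\begin{corollary}[the Andersen--Masbaum--Ueno conjecture]
For $\varphi$ as above and every large odd $r$, some $\Lambda_\bc$ has infinite order in the projective group.
\end{corollary}

{\it Proof.} The determinant of $\Lambda_\bc$ has modulus one, while for some $\bc$ an eigenvalue has modulus greater than one. \qed

\begin{corollary}
Every hyperbolic fibered link in a closed oriented $3$-manifold has a complement satisfying \eqref{CY}. Every cusped hyperbolic $3$-manifold has a finite cover satisfying \eqref{CY}.
\end{corollary}

{\it Proof.} For the first claim, apply Thm.\ref{main} to the monodromy of the open book. For the second, take an orientable fibered cover \cite{Wise}, and then a power of the monodromy that preserves each boundary component. \qed

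\section{Discussion}

\subsection{Beyond fibered links}

Prop.\ref{wronski} does not use the fibration. The fibration is needed in \S\S3--5, where long chains make the bounded losses at the junctions and at the ends negligible. We do not know a substitute for this in a general cusped manifold. Closed fibers are not covered either, since both the quantum torus and the ideal triangulation require boundary.

\subsection{Finer asymptotics and other roots of unity}

Our upper bound has a subexponential error, so it does not determine the power of $r$ or the torsion factor. Prop.\ref{level} has an analog at Kashaev's root $\zeta=e^{2\pi\ii/r}$. To treat the traces of the cyclic operators of \cite{Kim,Ish} by the same method, one would also need an analog of Prop.\ref{wronski} with insertions in the skein algebra. We have not proved this, and Kashaev's original conjecture is not claimed here.

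\end{document}
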